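\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\CC{{\mathbb{C}}}\def\PP{{\mathbb{P}}}\def\KK{{\mathbb{K}}}
\def\QQ{{\mathbb{Q}}}\def\ZZ{{\mathbb{Z}}}\def\RR{{\mathbb{R}}}
\def\cO{{\mathcal{O}}}\def\cE{{\mathcal{E}}}\def\cL{{\mathcal{L}}}\def\cG{{\mathcal{G}}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\dif}[1]{[\![#1]\!]}

\begin{document}

\title[Quantum cohomology of quadric surface bundles]{Quantum cohomology and birational geometry\\ of quadric surface bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a very general cubic or Gushel--Mukai fourfold is not birational to any quadric surface bundle. This was known for Verra fourfolds; here the base, the discriminant and the singularities of the bundle are arbitrary. More precisely, a smooth cubic or Gushel--Mukai fourfold birational to such a bundle has the integral transcendental lattice of a K3 surface twisted by a Brauer class of order at most two. If this lattice has rank $21$ and the twist cannot be removed, the fourfold is a cubic containing a plane. The main step is to show that the transcendental cohomology of a suitable model of any quadric surface bundle over a rational surface lies in a single Hodge atom.
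\end{abstract}

\maketitle

\section{Introduction}

Katzarkov, Kontsevich, Pantev and Yu \cite{kkpy} introduced Hodge atoms and used them to show that the very general cubic fourfold is irrational. The case of Gushel--Mukai fourfolds followed in \cite{bmp}. Atoms can also separate irrational fourfolds from one another. Benedetti, Gu\'er\'e, Manivel and Perrin \cite{bgmp} proved that if a cubic or Gushel--Mukai fourfold $Y$ is birational to a smooth Verra fourfold, then $H^4(Y,\QQ)_{\mathrm{van}}\simeq H^2(\Sigma,\QQ)(-1)$ for some projective K3 surface $\Sigma$. In particular $Y$ is not very general.

Verra fourfolds form one family of \emph{quadric surface bundles}, by which we mean fourfolds fibred over a surface whose generic fibre is a smooth quadric in $\PP^3$. Cubics blown up along a plane form another, and there are infinitely many more. The argument of \cite{bgmp} uses the small quantum cohomology of the Verra family and the existence of rational members in it. Neither ingredient is available for an arbitrary bundle, whose discriminant may have any degree and any singularities, and whose Clifford invariant may ramify.

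\medskip
We extend the theorem of \cite{bgmp} to all quadric surface bundles, with an integral conclusion. Let $T(Y)\subset H^4(Y,\ZZ)$ be the transcendental lattice, that is, the orthogonal complement of the Hodge classes. For a projective K3 surface $\Sigma$ and $\alpha\in\Br(\Sigma)=\mathrm{Hom}(T(\Sigma),\QQ/\ZZ)$, let $T(\Sigma,\alpha)$ be the kernel of $\alpha$. The twist $(-1)$ also changes the sign of the intersection form. We say that $Y$ has an \emph{associated K3 surface} if $T(Y)$ is Hodge isometric to some $T(\Sigma)(-1)$.

\begin{theorem}\label{main}
Let $Y$ be a smooth cubic or Gushel--Mukai fourfold.
\begin{enumerate}
\item If $Y$ is very general, it is not birational to any quadric surface bundle.
\item If $Y$ is birational to a quadric surface bundle, there are a projective K3 surface $\Sigma$, a class $\alpha\in\Br(\Sigma)$ with $2\alpha=0$, and an isometry of integral Hodge structures
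$$T(Y)\simeq T(\Sigma,\alpha)(-1).$$
\item Suppose that $T(Y)$ has rank $21$ and that $Y$ has no associated K3 surface. Then $Y$ is birational to a quadric surface bundle if and only if it is a cubic containing a plane.
\end{enumerate}
Assertion (2) holds for every smooth projective rationally connected fourfold with $h^{3,1}=1$.
\end{theorem}

\begin{remark}
The lattice $T(Y)$ has rank $22$ for $Y$ very general, and rank $21$ for $Y$ very general in a Noether--Lefschetz divisor. So among the Hassett divisors without an associated K3 surface \cite{hassett}, namely $\mathcal{C}_8,\mathcal{C}_{12},\mathcal{C}_{18},\mathcal{C}_{20},\mathcal{C}_{24},\dots$, only the first has a very general member birational to a quadric surface bundle. That member shows that $\alpha$ cannot be omitted from (2). Tensoring (2) with $\QQ$ and adding Hodge classes gives back the isomorphism of \cite{bgmp}.
\end{remark}

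The transcendental cohomology of a quadric surface bundle comes from the discriminant double cover $S$ of its base $B$. The difficulty is that $p_g(S)$ is unbounded, so that $T(Y)$ might be a small summand of this cohomology, split off by the quantum product. We prove that no splitting occurs (Theorem \ref{single}). Suppose that there are two eigenvalues, and consider the first curve class $\beta$ on $B$ in which they differ. Degeneration to the normal cone shows that $\beta$ is nef, and that after blowing up $B$ we may ignore any finite set of fibres. Associativity, together with a count of lines in the remaining fibres, then shows that $\beta$ has degree $-1$ on an effective $\QQ$-divisor. This is a contradiction.

\subsection*{Comparison to earlier work}
Gu\'er\'e \cite{jg} showed that a rational cubic has the rational Hodge structure of a K3 surface. An integral birational invariant built from Gromov--Witten operators appeared in \cite{openai}. Gu\'er\'e \cite{jg2} derived it from Iritani's blow-up formula, and deduced that rational cubic, Gushel--Mukai and Verra fourfolds have associated K3 surfaces. Section \ref{sec:blocks} is a version of this invariant, which we reprove because we need to follow curve classes as well. Fay \cite{fay} used Hasse invariants to find special cubic and Gushel--Mukai fourfolds which are not birational to smooth Verra fourfolds, and Hodge general K\"uchle fourfolds of type (c5) are treated in \cite{bfgmp}. In the other direction, families of birational cubic and Verra fourfolds are given in \cite{gvg}.

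Fibrewise quantum products are used for conic bundles in \cite{ckpz}. We rely on the correspondence between absolute and relative invariants of Maulik and Pandharipande \cite{mp}, and the idea of applying such a correspondence to a minimal nonzero invariant comes from Hu, Li and Ruan \cite{hlr}. For a smooth discriminant, the lattice in Proposition \ref{toroidal} is classical \cite{voisin,laszlo,vg}. The new ingredient is Theorem \ref{single}.

\section{Quadric surface bundles}

We work over $\CC$. Integral cohomology is taken modulo torsion, and curve classes modulo numerical equivalence. We write $\gamma'\le\gamma$ if $\gamma-\gamma'$ is effective. We denote by $A^i=A^i(X)\subset H^{2i}(X,\CC)$ the span of the Hodge classes, and put $A=\bigoplus A^i$. All our fourfolds are rationally connected. Their Hodge classes are therefore algebraic \cite{cm}, and $H^{3,1}$ is their only Hodge summand $H^{p,q}$ with $p-q=2$ that can be nonzero.

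\subsection{Transcendental cohomology}
Fix a nondegenerate quadratic form $\varphi$ of rank four over the function field $\KK$ of a rational surface, and let $F\subset\PP^3_\KK$ be its quadric. A \emph{model} is a smooth projective fourfold $X$ with a morphism $f:X\to B$ with generic fibre $F$, where $B$ is a smooth projective surface with function field $\KK$. A subvariety of $X$ is \emph{vertical} if it does not dominate $B$. A class in $H^{3,1}(X)$ is \emph{horizontal} if it pulls back to zero on every smooth projective variety mapping to $X$ with vertical image.

Let $S$ be a smooth projective surface with function field $\KK(\sqrt{\det\varphi})$. If this extension is nontrivial, we choose $S$ so that the Galois involution $\iota$ is regular. It acts by $-1$ on $T(S)$, because $p_g(B)=0$.

\begin{prop}\label{toroidal}
There is a model $X$ such that $H^{3,1}(X)$ is horizontal and $T(X)$ is Hodge isometric to a sublattice of index at most two in $T(S)(-1)$.
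\end{prop}

\begin{proof}
Write $\varphi=\langle 1,a_1,a_2,a_3\rangle$ up to a scalar. Choose $B$ so that the divisors of the $a_j$ are supported on a simple normal crossing curve $C$. Let $B'$ be the normalization of $B$ in $\KK(\sqrt{a_1},\sqrt{a_2},\sqrt{a_3})$. Its Galois group $\cG\subset\{\pm1\}^3$ acts by sign changes on the Fermat quadric $F_0$. The quotient $\overline X=(B'\times F_0)/\cG$ has generic fibre $F$ and is smooth over $B\setminus C$. It is a normal finite cover of $B\times\PP^2$, unramified outside $C\times \PP^2$ and the product of $B$ with four general lines. Hence it is toroidal. Let $X\to\overline X$ be a projective toroidal resolution which is an isomorphism over the smooth locus.

Each exceptional divisor is fibred in toric varieties over a stratum lying above $C$. This stratum is a point, a curve, or a surface dominated by $F_0$ or by the product of a curve and a conic. So the exceptional divisors have $h^{2,0}=0$. Since $\overline X$ has quotient singularities, $H^4(X,\QQ)$ is the direct sum of $H^4(\overline X,\QQ)$ and of a space of classes supported on these divisors. Therefore
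$$H^{3,1}(X)=\big(H^{2,0}(B')\otimes H^2(F_0)\big)^{\cG}.$$
These classes are horizontal. The group $\cG$ acts on $H^2(F_0)$ by $1\oplus\det$, so $h^{3,1}(X)=p_g(S)$. If $p_g(S)=0$ there is nothing more to prove, and we assume the contrary.

The lines on $F$ form a conic over $\CC(S)$. Let $p:P\to S$ be a smooth projective threefold with this generic fibre, chosen so that $P\to B$ is a morphism. Let $S^\circ\subset S$ be the complement of a curve, such that $p$ is smooth over $S^\circ$. An oriented $2$-sphere bundle over a real surface has a section, which can be prescribed on finitely many discs. Thus every class in $H_2(S^\circ,\ZZ)$ lifts to $p^{-1}(S^\circ)$. Moreover $p$ has local analytic sections at general points of $S\setminus S^\circ$, so $p_*:H_2(P,\ZZ)\to H_2(S,\ZZ)$ is onto.

Let $T'\subset H_2(P,\ZZ)$ be the orthogonal complement of the divisors. Since $H^{2,0}(P)=p^*H^{2,0}(S)$, the map $p_*$ embeds $T'$ in $T(S)$ with finite index. A class in $T(S)$ comes from $H_2(S^\circ,\ZZ)$, and a lift to $p^{-1}(S^\circ)$ is orthogonal to all divisors not dominating $S$. Modulo these, the divisor class group of $P$ has one generator, of degree one or two on the fibres. If the lift has even degree on this generator, we can move it into $T'$ by adding fibres. Hence $p_*T'$ has index at most two in $T(S)$.

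The universal line gives adjoint maps $b:H_2(P,\ZZ)\to H^4(X,\ZZ)$ and $a:H^4(X,\ZZ)\to H^2(P,\ZZ)$, with $b(T')\subset T(X)$. Two lines on a quadric have intersection number one if they belong to opposite rulings, and zero otherwise. So $a\circ b$ is induced by the pull-back to $P\times P$ of the graph of $\iota$, plus a combination of products of two divisors lying over curves in $B$. It follows that
$$(by,by')=(p_*y,\iota_*p_*y')=-(p_*y,p_*y')\qquad\text{for }y,y'\in T'.$$
Thus $b\circ p_*^{-1}:T(S)_\QQ(-1)\to T(X)_\QQ$ is a Hodge isometry; it is onto because $h^{3,1}(X)=p_g(S)$. If it sends $s$ to $t\in T(X)$, then $p^*s=-a(t)$ is integral, and so is $s$ by the surjectivity of $p_*$. This places $T(X)$ between $p_*T'$ and $T(S)$.
\end{proof}

\subsection{Standard models and their lines}\label{sec:standard}
Suppose that $\det\varphi$ is not a square, and let $B$ be any smooth projective surface with function field $\KK$. At the generic point of a curve with local equation $t$, the form $\varphi$ is similar to one of
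\begin{equation}\label{forms}
\langle a_0,a_1,a_2,a_3\rangle,\qquad \langle a_0,a_1,a_2,ta_3\rangle,\qquad \langle a_0,a_1,ta_2,ta_3\rangle,
\end{equation}
where the $a_j$ are units. In the third case we may assume that neither $-a_0a_1$ nor $-a_2a_3$ is a square modulo $t$. Indeed, if $-a_2a_3$ is a square modulo $t$, then $\langle a_2,a_3\rangle$ represents an element of valuation one, so $\langle ta_2,ta_3\rangle$ can be diagonalized with unit entries. Multiplication by $t$ exchanges the roles of the two pairs.

These local choices define a reflexive, hence locally free, sheaf $\cE$ of rank four with a quadratic form with values in a line bundle $\cL$. Put $e=c_1(\cE)$ and $L=c_1(\cL)$. After a twist, the hyperplane class $\xi$ on the bundle of lines $\PP(\cE)$ is very ample. The form defines a hypersurface $X_0\subset\PP(\cE)$ of class $2\xi+L$; we omit pull-backs from the notation. Its discriminant has class $4L-2e$ and equals $\Delta_1+2\Delta_2$, where $\Delta_1$ and $\Delta_2=\sum\Gamma_i$ are the unions of the curves of the second and third types in \eqref{forms}.

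Choose a nonempty finite set $\Omega\subset B$ meeting every component of $\Delta_1\cup\Delta_2$. We take it so large that on $B^\circ=B\setminus\Omega$ this curve is smooth and the normal forms \eqref{forms} hold near every point. Over $B^\circ$, a fibre above $\Gamma_i$ is a pair of planes, and $X_0$ is singular at two points of their common line, which we call the nodes. Transversally these are ordinary double points of threefolds, and there are no other singularities. A \emph{standard model} is a model $X\to X_0$ such that:
\begin{itemize}
\item over $B^\circ$, it is the blow-up of the curves of nodes;
\item $f$ factors through the blow-up of $B$ at $\Omega$, and the components of the divisor $f^{-1}(\Omega)$ are smooth.
\end{itemize}
Such a model exists by resolution of singularities.

Let $I\subset A$ be the span of the cycles supported in $f^{-1}(\Omega)$, and write $\equiv$ for equality modulo $I$. A cycle in a fibre over $B^\circ$ moves along a component of the discriminant, or along its complement, and so specializes to a cycle over $\Omega$. Hence $I$ contains all cycles supported in finitely many fibres.

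Over $\Gamma_i\cap B^\circ$, a fibre of $X$ consists of two exceptional quadrics and two planes, each plane being blown up at the two nodes. The quadrics sweep out a divisor $G_i$ and the planes a divisor $G_i'$. Both are irreducible, by our assumption on \eqref{forms}. Put $G=\sum G_i$. Let $g_i$ be the class of a line in an exceptional quadric, $r_i$ the class of the strict transform of the line joining the nodes, and $R_i$ the surface swept out by the latter. Let $\ell$ be the class of a line in a smooth fibre. Modulo $I$, the divisors are spanned by $\xi$, the $G_i$ and the classes from $B$. We have
$$\xi\cdot g_i=0,\quad G_i\cdot g_i=-1,\qquad \xi\cdot r_i=1,\quad G_i\cdot r_i=2,\qquad \ell=r_i+2g_i .$$
The two planes meet each exceptional quadric in two lines of opposite rulings, so the four lines obtained in this way sweep out the class $-G_i^2$. This gives
\begin{equation}\label{classical}
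\Gamma_i\equiv G_i+G_i',\qquad \xi G_i\equiv0,\qquad \xi\Gamma_i\equiv 2R_i-G_i^2 .
\end{equation}
By adjunction,
\begin{equation}\label{c1}
c_1(X)\equiv 2\xi+L-G-\big(K_B+\tfrac12\Delta_1+\Delta_2\big).
\end{equation}
In particular $r_i$, $g_i$ and $\ell$ have anticanonical degrees $0$, $1$ and $2$.

\subsection{Algebraic classes}
Let $X$ be a standard model, and let $J\subset A$ be spanned by $I$ and by all products of divisors. Suppose that $C\subset B$ is a curve, not contained in the discriminant, over whose function field both rulings are defined. The difference of the two rulings then gives a class $\nu_C\in A^2$ supported over $C$, well defined modulo $I$. Let $N\subset A^2$ be the span of these classes.

\begin{lemma}\label{classes}
We have $A=J+N$. Every $z\in A^3$ satisfies $z\equiv\frac12(f_*z)\,\xi^2$. In particular $\xi^3\equiv M\xi^2$, where $M=\frac12L-e$.
\end{lemma}

\begin{proof}
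The fibres are rationally chain connected. So a $1$-cycle lying over a curve in $B$ is determined modulo $I$ by its degree over that curve. Since $f_*\xi^3=L-2e$, this proves the last two assertions.

It remains to consider surfaces. As $CH_0(F)_\QQ$ is spanned by $\xi^2$, we are reduced to surfaces dominating a curve $C\subset B$. Modulo $I$, these are given by Galois invariant $1$-cycles on the geometric generic fibre over $C$. If $C\not\subset\Delta_2$, they are combinations of $\xi C$ and possibly $\nu_C$. If $C=\Gamma_i$, the $1$-cycles are spanned by $r_i$ and by the four rulings of the exceptional quadrics, which are indexed by a plane and a node. When the Galois group permutes these rulings transitively, we get only $R_i$ and $G_i^2$, which lie in $J$ by \eqref{classical}.

Otherwise there are two orbits, with sums $g^+$ and $g^-$, and $\Gamma_i$ splits in the normalization $S_0$ of $B$ in $\CC(S)$. Choose $\rho\in\CC(S)$ with a simple zero along one curve of $S_0$ over $\Gamma_i$, and invertible along all the other curves over the discriminant. Let $Z\subset X\times_BS_0$ be the closure of a divisor of bidegree $(2,0)$ on $F_{\CC(S)}$. Pushing forward the divisor of $\rho|_Z$ shows that the specialization of the class $(2,0)$ along $\Gamma_i$ lies in $J+N$. The same holds for $(0,2)$. These two specializations are distinct on the fibre, because they have different degrees on $Z$. They are exchanged by the reflection in the last coordinate, which fixes $r_i$ and swaps $g^+$ and $g^-$. So their difference is a nonzero multiple of $g^+-g^-$, which therefore lies in $J+N$.
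\end{proof}

\section{The quantum product}

\subsection{Quantum multiplication on the transcendental cohomology}\label{sec:blocks}
Let $X$ be a smooth projective rationally connected fourfold. All Gromov--Witten invariants have genus zero. We use the quantum product $\star$ with parameter $\tau\in A^{\ge2}$, over the Novikov ring $\Lambda=\CC[\tau][[Q]]$. For $a\in A^{\ge2}$, let $\partial_a$ be the derivative in the direction $a$. For $a\in A^1$, put $\partial_aQ^\gamma=(a\cdot\gamma)Q^\gamma$. We extend $a\mapsto\partial_a$ linearly over $\Lambda$. The \emph{support} of a series is the set of classes $\gamma$ for which $Q^\gamma$ has a nonzero coefficient.

Define an endomorphism $U=\sum_{\gamma\ne0}Q^\gamma U_\gamma$ of $H^{3,1}(X)\otimes\Lambda$ by
$$(U_\gamma\sigma,\overline{\sigma}')=\sum_{k\ge0}\frac1{k!}\langle\sigma,\overline\sigma',\tau^{\otimes k}\rangle_\gamma .$$
Give weight $i-1$ to the coordinates on $A^i$. By the dimension axiom, $U_\gamma$ is a homogeneous polynomial of weight $c_1(X)\cdot\gamma-1$. A class $a\in A^{>0}$ acts on $H^{3,1}(X)$ by $a\star\sigma=(\partial_aU)\sigma$, and the Euler field acts by $U$ itself.

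\begin{lemma}\label{constant}
There is an orthogonal decomposition $H^{3,1}(X)=\bigoplus V_j$ into complex subspaces on which $U$ acts by pairwise distinct scalars $u_j\in\Lambda$.
\end{lemma}

\begin{proof}
The form $(\sigma,\overline\sigma')$ is definite on $H^{3,1}(X)$, and $U$ is hermitian for it. The fraction field of $\RR[\tau][[Q]]$ is formally real, so $U$ is diagonalizable over an algebraic extension. Its spectral projectors $P_j$ commute with $\partial_aU$, because $\star$ is commutative and associative. Differentiating $UP_j=u_jP_j$ and multiplying by $P_i$ gives $P_i\,\partial_aP_j=0$ for $i\neq j$. Since $\sum P_i=1$, we get $\partial_aP_j=0$ for all $a$. Hence $P_j$ has complex entries.
\end{proof}

We call the $V_j$ the \emph{eigenspaces} of $X$. A \emph{block} of $X$ is a primitive Hodge sublattice of $T(X)$ whose $(3,1)$-part is an eigenspace.

Let $\epsilon:\widetilde X\to X$ be the blow-up of a smooth connected centre $Z$. Then $T(\widetilde X)=T(X)\oplus T(Z)(-1)$ as Hodge lattices, where we put $T(Z)=0$ unless $Z$ is a surface.

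\begin{prop}\label{blowup}
The eigenspaces of $\widetilde X$ are the $\epsilon^*V_j$ and, if it is nonzero, the $(3,1)$-part of $T(Z)(-1)$. So the blocks of $\widetilde X$ are those of $X$ and, if it is nonzero, $T(Z)(-1)$.

Moreover, let $f:X\to B$ be a morphism to a projective variety and $H$ an ample real class on $B$. For $i\ne j$, the set of classes in $f_*\Supp(u_i-u_j)$ of least $H$-degree is the same on $X$ and on $\widetilde X$.
\end{prop}

\begin{proof}
We use \cite[Theorem 5.18]{iritani}, restricted to Hodge parameters as in \cite[Section 3]{notes}. Here the parameters have components $\tau_0\in A^0$ and $\tau_1\in A^1$ as well, and the Euler field acts on $V_j$ by $\hat u_j=\tau_0+u_j(Qe^{\tau_1},\tau_{\ge2})$. Let $E$ be the exceptional divisor, and identify the Novikov monomial of a class $\tilde\gamma$ on $\widetilde X$ with $Q^{\epsilon_*\tilde\gamma}\mathfrak q^{-E\cdot\tilde\gamma}$.

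The theorem provides an invertible formal change of variables $\tilde\tau\mapsto(\tau,(\varsigma_k))$, and an isomorphism $\Psi$ from $H^*(\widetilde X)$ to the sum of $H^*(X)$ and $\operatorname{codim}Z-1$ copies of $H^*(Z)$. Both are power series in $Q$ and $\tilde\tau$, with coefficients Laurent in a root of $\mathfrak q$. The map $\Psi$ preserves $p-q$ and intertwines the Euler multiplications. At $Q=\tilde\tau=0$ we have $\tau\in A^{\geq 2}[\mathfrak q^{-1}]$, and the first component of $\Psi$ is $\epsilon_*+O(\mathfrak q^{-1})$.

If $Z$ is a surface, the divisor axiom shows that the Euler field acts on $H^{2,0}(Z)$ by a scalar, the degree zero component of $\varsigma$. So the eigenvalues on $H^{3,1}(\widetilde X)$ are the $\hat u_j(\tau(\tilde\tau))$ and, if $p_g(Z)>0$, this scalar. They are distinct because the change of variables is invertible. The spectral projectors are constant by Lemma \ref{constant}, so they are also intertwined by the leading term $\epsilon_*$. The last eigenspace is therefore the kernel of $\epsilon_*$, and by orthogonality the others are the $\epsilon^*V_j$.

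Finally, every exponent of $Q$ in $(\hat u_i-\hat u_j)(\tau(\tilde\tau))$ is at least some $\gamma\in\Supp(u_i-u_j)$. If $\gamma$ is minimal in this support, its coefficient stays nonzero after the substitution, since $\tilde\tau\mapsto\tau$ is a submersion at $Q=0$. This proves the last assertion.
\end{proof}

\begin{coro}\label{follow}
Let $X$ and $Y$ be birational smooth projective rationally connected fourfolds, with $h^{3,1}(Y)=1$. Then $T(Y)$ is Hodge isometric to a block of $X$, or to $T(Z)(-1)$ for a smooth projective surface $Z$ with $p_g(Z)=1$.
\end{coro}

\begin{proof}
The lattice $T(Y)$ is a block. Follow it along a weak factorization \cite{akmw}. By Proposition \ref{blowup} it survives each step, unless it is the block of the centre of a blow-down.
\end{proof}

\subsection{Quantum products along the fibres}
Now let $X$ be a standard model. Let $a\circ b$ be the part of $a\star b$ coming from classes $\kappa$ with $f_*\kappa=0$, and let $a\circ_kb$ be the part where moreover $\xi\cdot\kappa=k$. Put $q=Q^\ell$ and $x_i=Q^{g_i}$. The moduli spaces for these classes map to $B$. So we can represent the products by algebraic cycles and compute these over open subsets of $B$.

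\begin{lemma}\label{chi}
Let $u$ be the eigenvalue of a horizontal eigenspace, and let $\chi(a)$ be the part of $\partial_au$ coming from classes with $f_*\kappa=0$. Then $\chi$ does not depend on the eigenspace, and $\chi=\sum_{k\ge1}q^k\chi_k$. At $\tau=0$, the form $\chi_1$ vanishes on $A^1$, and $\chi_1(\xi^2)=-2$.
\end{lemma}

\begin{proof}
Each coefficient of $U_\kappa$ is induced by a $4$-cycle on $X\times_BX$. Its components not dominating $B$ pair horizontal classes to zero. Since $\det\varphi$ is not a square, $CH^2(F\times F)_\QQ$ is spanned by the diagonal and the classes $\xi^i\times\xi^{2-i}$. The latter do not contribute, because cup product with $\xi$ kills $H^{3,1}$ and $H^{1,3}$. So the cycle acts on any horizontal eigenspace by the coefficient of the diagonal. This is also its eigenvalue on the difference $\ell_1-\ell_2$ of the rulings of a general fibre, and it vanishes unless $\kappa$ is a multiple of $\ell$.

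At $\tau=0$, the form $\chi_1$ vanishes on divisors for dimension reasons. On a smooth quadric we have $\xi^2\star(\ell_1-\ell_2)=2q(\ell_2-\ell_1)$, which gives the last claim.
\end{proof}

\begin{lemma}\label{linear}
Take $\tau=\nu\in N$. The terms linear in $\nu$ of $G_i\circ G_i$ and $\xi\circ G_i$ lie in $I$. The component in $A^2$ of the term linear in $\nu$ of $\xi\circ_1\xi^2$ is $-2q\nu$ modulo $I$.
\end{lemma}

\begin{proof}
We may take $\nu=\nu_C$. A connected curve in a fibre with nonzero degree on $G_i$ lies over $\Gamma_i$. If it also meets $\nu_C$, it lies over the finite set $C\cap\Gamma_i$. This proves the first assertion. The second cycle is supported over $C$, and over a general point of $C$ it is the product on a smooth quadric computed above.
\end{proof}

\begin{prop}\label{products}
At $\tau=0$ we have, modulo $I+A^3$,
\begin{align*}
G_i\circ_0G_i&=G_i^2+2x_iG_i,\\
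\xi\circ_1G_i&=2qx_i^{-2}R_i+2qx_i^{-1}G_i',\\
\xi\circ_1\xi^2&=q\sum_ix_i^{-1}(2\xi\Gamma_i+G_i^2)+q\,(2\xi+3L-2e-2G).
\end{align*}
\end{prop}

\begin{proof}
We work over $B^\circ$. A connected curve in a fibre with $\xi$-degree zero lies in some $G_i$. One with $\xi$-degree one is the strict transform of a line, possibly together with curves in $G_i$. No multiple of the unit class occurs, since curves of class $2g_i$ or $r_i+3g_i$ do not cover $X$. By the dimension axiom, this leaves the classes $g_i$, $r_i$, $r_i+g_i$ and $\ell$.

Represent $\xi^2$ by the surface $Z$ cut out by two general sections of $\xi$. Their common kernel is a subbundle $W\subset\cE$ of rank two, with $c_1(W)=e$. The surface $Z$ meets a general fibre over $\Gamma_i$ in one general point of each plane.

\smallskip
\emph{The class $g_i$.} The lines in the exceptional quadrics have normal bundle $\cO^2\oplus\cO(-1)$ and cover $G_i$ twice. This gives the first formula.

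\smallskip
\emph{The class $r_i$.} These curves have normal bundle $\cO\oplus\cO(-1)^2$ and cover $R_i$ once. They contribute $2R_i$ to the second product, and a class in $A^3$ to the third.

\smallskip
\emph{The class $r_i+g_i$.} Through a general point of $G_i'$ there are two stable maps, the lines joining it to the nodes. They have normal bundle $\cO^2\oplus\cO(-1)$. A reducible stable map consists of the line joining the nodes and a line of $G_i$ meeting it, so no stable map passes through a general point of $G_i$. Both $\xi$ and $G_i$ have degree one on this class, so it contributes $2G_i'$ to the second product. The four lines joining the points of $Z$ to the nodes sweep out the class $2\xi\Gamma_i+G_i^2$, which is the contribution to the third.

\smallskip
\emph{The class $\ell$.} Since $G_i\cdot\ell=0$, this class only contributes to the third product. The contribution is a divisor supported on the union of the curves meeting $Z$, so its only possible vertical components are the $G_i$ and the $G_i'$. On a general fibre it consists of the four lines through the two points of $Z$, each counted once.

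For $y\in X_0$, consider the Gram determinant of $y$ and a basis of $W$. It is a section of a line bundle of class $2\xi+3L-2e$, and on a general fibre it cuts out those four lines. Its divisor has no vertical component away from $\Delta_2$. Near a general point of $\Gamma_i$ the form splits as $\varphi_W\perp t\varphi'$, with $\varphi_W$ and $\varphi'$ nondegenerate, and the determinant is a unit times $t\varphi'(y)$. It vanishes to order one along $G_i'$ and to order two along $G_i$. So the dominant part of our divisor has class
$$2\xi+3L-2e-\sum_i(G_i'+2G_i).$$

Exactly one stable map of class $\ell$ joins $Z$ to a general point of $G_i'$, namely a line in one of the planes. Its normal bundle is an extension of $\cO(1)$, $\cO(-1)$ and $\cO$, so it is unobstructed, and $G_i'$ occurs with coefficient one. A stable map joining $Z$ to a point of $G_i$ consists of a line from $Z$ to a node and a line in $G_i$ meeting it. There are finitely many of these in a general fibre over $\Gamma_i$, so $G_i$ does not occur. The total is $2\xi+3L-2e-2G$.
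\end{proof}

\section{Indecomposability of the transcendental cohomology}

\begin{theorem}\label{single}
The model of Proposition \ref{toroidal} has at most one eigenspace. Equivalently, every Hodge class acts on its $H^{3,1}$ by a scalar under the big quantum product with Hodge parameters.
\end{theorem}

The proof occupies this section. Suppose that $V_1$ and $V_2$ are two distinct eigenspaces. Then $p_g(S)>0$, and $\det\varphi$ is not a square.

Consider all models whose base dominates the base of the given one. Two models over the same surface are joined by a weak factorization through models over that surface, with vertical centres \cite[Theorem 0.1.1]{akmw}. Horizontality is preserved at each step. The eigenspace of a centre is not horizontal, since it restricts injectively to the exceptional divisor. By Proposition \ref{blowup}, $V_1$ and $V_2$ are therefore horizontal eigenspaces of all these models. On each of them we put
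$$\delta=u_1-u_2=\sum_\gamma Q^\gamma\delta_\gamma\neq0 .$$

A class $\beta$ on $B$ is \emph{leading} if some ample real class $H$ attains its minimum on $f_*\Supp\delta$ at $\beta$ only. A general $H$ gives a leading class. By Proposition \ref{blowup}, the notion depends on $B$ and not on the model over $B$. We say that $\gamma$ lies \emph{over} $\beta$ if $f_*\gamma=\beta$.

\subsection{Degeneration along a vertical divisor}
Choose $\sigma_j\in V_j$ with $(\sigma_1,\overline\sigma_1)=(\sigma_2,\overline\sigma_2)\ne0$. For a list $\omega$ of descendant insertions $a\psi^k$ with $a\in A$, put
$$\dif{\omega}_\gamma=\langle\sigma_1,\overline\sigma_1,\omega\rangle_\gamma-\langle\sigma_2,\overline\sigma_2,\omega\rangle_\gamma .$$
Without $\psi$-classes, these numbers are multiples of the Taylor coefficients of $\delta_\gamma$. The topological recursion relation, applied with the first two marked points, reads
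\begin{equation}\label{trr}
\dif{a\psi^{k+1},\omega}_\gamma=\sum\dif{b,\omega''}_{\gamma''}.
\end{equation}
The sum is over the splittings $\omega=\omega'\sqcup\omega''$ and $\gamma=\gamma'+\gamma''$, and $b\in A$ is defined by $(b,\cdot)=\langle a\psi^k,\omega',\cdot\rangle_{\gamma'}$. Hence $\dif{\omega}_\gamma=0$ unless $\gamma\ge\gamma''$ for some $\gamma''\in\Supp\delta$.

\begin{lemma}\label{reduction}
Let $i:D\hookrightarrow X$ be a smooth vertical divisor. Suppose that $D\cdot\gamma<0$, or that $D\cdot\gamma=0$ and some class in $\omega$ belongs to $i_*A(D)$. Then $\dif{\omega}_\gamma$ is a linear combination of numbers $\dif{\omega'}_{\gamma'}$, where $\gamma'<\gamma$ and some class in $\omega'$ belongs to $i_*A(D)$.
\end{lemma}

\begin{proof}
Degenerate $X$ to $X\cup_D\PP_D$, where $\PP_D=\PP(N_{D/X}\oplus\cO)$. The degeneration formula \cite{li} expresses an invariant of class $\gamma$ as a sum over trees. The vertices carry connected relative invariants of $\PP_D$, or of $(X,D)$ in classes at most $\gamma$. An insertion $i_*\theta$ can be specialized to the zero section of $\PP_D$. The classes $\sigma_j$ and $\overline\sigma_j$ vanish on $D$, so they stay on $X$.

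We recall the result of \cite[Section 2]{mp}. Let $\mu=\{(\mu_k,\theta_k)\}$ be a partition of $D\cdot\gamma$ weighted by classes on $D$, and let $\varpi$ be any list of insertions. Apply the degeneration formula to
\begin{equation}\label{absolute}
\big\langle\varpi,\ (i_*\theta_1)\psi^{\mu_1-1},\ (i_*\theta_2)\psi^{\mu_2-1},\dots\big\rangle_\gamma ,
\end{equation}
with the $i_*\theta_k$ on $\PP_D$. The result is a nonzero multiple of the relative invariant $\langle\varpi\,|\,\mu\rangle_\gamma$, plus terms in which all invariants of $(X,D)$ are lower for a certain partial order. This order has no infinite descending chain. If $\mu$ is nonempty, every tree has a vertex on $\PP_D$, so all the partitions that occur are nonempty. Note also that a branch of a tree whose insertions are all Hodge classes contributes a Hodge class on $D$, because virtual classes are algebraic.

Call an invariant of $(X,D)$ \emph{mixed} if one insertion is $\sigma_j$, one weight $\theta$ is arbitrary, and all the other insertions and weights are Hodge classes. We claim that mixed invariants vanish. By topological recursion and the divisor axiom, the associated invariant \eqref{absolute} is obtained by applying to $\sigma_j$ operators defined by primary invariants with Hodge insertions, and pairing the results with classes pushed forward from $D$. These operators preserve $V_j$, which restricts to zero on $D$. So \eqref{absolute} is zero. In each tree of its degeneration formula, the vertex carrying $\sigma_j$ is again mixed. The claim follows by induction on the order.

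Now degenerate $\dif{\omega}_\gamma$. The trees in which $\sigma_j$ and $\overline\sigma_j$ lie on different vertices contain a mixed invariant, and contribute zero. The other trees give a linear combination of relative differences $\dif{\omega'|\,\mu}_{\gamma'}$ with Hodge weights. Our hypothesis excludes the tree with a single vertex on $X$. So $\mu$ is nonempty and $D\cdot\gamma'>0$, which forces $\gamma'<\gamma$. Finally, apply the same remarks to \eqref{absolute} and use induction on the order. This expresses each $\dif{\omega'|\,\mu}_{\gamma'}$ through absolute differences of class at most $\gamma'$ with an insertion from $i_*A(D)$.
\end{proof}

\subsection{Positivity of the leading class}

\begin{prop}\label{nef}
Every leading class $\beta$ is nef.
\end{prop}

\begin{proof}
Let $C\subset B$ be a curve. Choose a model on which the components of $f^*C$ are smooth, and a class $\gamma\in\Supp\delta$ which is minimal among those over $\beta$. It is minimal in $\Supp\delta$, so all differences in classes $\gamma'<\gamma$ vanish. By Lemma \ref{reduction}, $\gamma$ has nonnegative degree on each component of $f^*C$. Hence $C\cdot\beta\ge0$.
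\end{proof}

In particular $\beta^2$ is a nonnegative integer. From now on we fix a surface $B$ and a leading class $\beta$ on it for which $\beta^2$ is as small as possible. Let $X$ be a standard model over $B$, and let $\delta_\beta$ be the part of $\delta$ over $\beta$.

\begin{prop}\label{points}
We have $\partial_a\delta_\beta=0$ for all $a\in I$.
\end{prop}

\begin{proof}
Suppose not. Then some $\dif{\omega}_\gamma$ is nonzero, with $\gamma$ over $\beta$ and with an insertion in $I$. Choose it with $\gamma$ minimal. By linearity, we may assume that this insertion comes from one component $D_0$ of $f^{-1}(\Omega)$. All differences of class $\gamma'<\gamma$ with an insertion in $I$ vanish, either by minimality or because $\beta$ is leading. So Lemma \ref{reduction} gives $D\cdot\gamma\ge0$ for every component $D$ of $f^{-1}(\Omega)$, and $D_0\cdot\gamma>0$. Let $E=\sum E_j$ be the exceptional divisor of the blow-up $\widetilde B$ of $B$ at $\Omega$. We conclude that $E\cdot\gamma>0$.

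We also have $\gamma\in\Supp\delta$. Indeed, in a nonzero term of \eqref{trr} the class $\gamma''$ lies over $\beta$, so $f_*\gamma'=0$. If the insertion from $I$ is among those defining $b$, the curves of class $\gamma'$ meeting it lie over $\Omega$, and $b\in I$. So every nonzero term still has an insertion in $I$, and $\gamma''=\gamma$ by minimality. Repeating this removes all $\psi$-classes.

Let $H$ be an ample class for which $\beta$ is leading. For small $\varepsilon>0$, the class $H-\varepsilon E$ is ample on $\widetilde B$. Its minimum on $\Supp\delta$ is attained at classes over $\beta$ of maximal $E$-degree, and we have seen that this degree is positive. After a small perturbation we obtain a leading class $\beta-\sum k_jE_j$ on $\widetilde B$, with $\sum k_j>0$. Its square is $\beta^2-\sum k_j^2$, which contradicts the choice of $\beta$.
\end{proof}

\subsection{Associativity at first order}

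\begin{prop}\label{degree}
We have $\big(K_B+\frac12\Delta_1+\frac12\Delta_2\big)\cdot\beta=-1$.
\end{prop}

\begin{proof}
For $a,b\in A^{>0}$, associativity gives $\partial_{a\star b}u_j=\partial_au_j\,\partial_bu_j$, with the convention $\partial_1u_j=1$. Subtract the equations for $j=1$ and $j=2$, and keep the part over $\beta$. Since $\beta$ is leading, Lemma \ref{chi} gives
\begin{equation}\label{wdvv}
\partial_{a\circ b}\,\delta_\beta=\chi(a)\,\partial_b\delta_\beta+\chi(b)\,\partial_a\delta_\beta ,
\end{equation}
where $\partial_1\delta_\beta=0$. By Proposition \ref{points}, only the class of $a\circ b$ modulo $I$ matters.

Let $\delta^0$ be the part of $\delta_\beta$ of least $\xi$-degree. The lowest order of \eqref{wdvv} is
\begin{equation}\label{order0}
\partial_{a\circ_0b}\,\delta^0=0 .
\end{equation}
If $a$ is $\xi$ or a divisor from $B$, then $a\circ_0b$ is the cup product. So the derivatives of $\delta^0$ along $\xi^2$ and $\xi\Gamma_i$ vanish. By Lemma \ref{classes}, so do those along $A^3$, and along $A^4\subset I$.

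At the next order, apply \eqref{wdvv} to $(\xi,G_i)$ and use $\xi G_i\equiv0$. Apply it also to $(\xi,\xi^2)$ and to $(M,\xi^2)$, subtract, and use $\xi^3\equiv M\xi^2$. We get
\begin{align}
\partial_{\xi\circ_1G_i}\,\delta^0&=q\chi_1(\xi)\,\partial_{G_i}\delta^0+q\chi_1(G_i)\,\partial_\xi\delta^0,\label{order1a}\\
\partial_{\xi\circ_1\xi^2}\,\delta^0&=q\chi_1(\xi^2)\,\partial_{\xi-M}\,\delta^0 .\label{order1b}
\end{align}

We next extract the lowest order in $\tau$. Let $n+1$ be the least anticanonical degree in $\Supp\delta^0$, and let $\eta$ be the sum of the terms of $\delta^0$ of this degree. The quantum corrections in $a\circ_0b$ lie in $I$ or involve positive powers of the $x_i$, which have positive anticanonical degree. So \eqref{order0} gives $\partial_{ab}\eta=0$. Thus $\eta$ is constant along $J\cap A^{\ge2}$. By Lemma \ref{classes}, it is a nonzero homogeneous polynomial of degree $n$ on $N$.

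Restrict all series to $\tau=\nu\in N$. For $a\in J$, the series $\partial_a\delta^0$ has no term of degree less than $n$ in $\nu$. This is clear for divisors. It holds for $a\in J\cap A^2$ because $\partial_a\eta=0$, and for $a\in A^{\geq3}$ the series vanishes. Let $\lambda(a)$ be its term of degree $n$. For a divisor $a$ we have $\lambda(a)=\partial_a\eta$. For $a\in N$, the series $\partial_a\delta^0$ begins with $\partial_a\eta$, in degree $n-1$.

Now take the terms of degree $n$ in \eqref{order0} for $a=b=G_i$, in \eqref{order1a} and in \eqref{order1b}. The three products belong to $J$ at $\nu=0$, by Proposition \ref{products}. So each left hand side is the sum of two terms: the value of $\lambda$ on the product at $\nu=0$, and the derivative of $\eta$ along the $A^2$-component of the term linear in $\nu$. By Lemma \ref{linear} and Euler's identity, the second term is zero in the first two equations and $-2qn\eta$ in the third. The right hand sides are given by Lemma \ref{chi}.

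The first equation, together with \eqref{classical}, gives
$$\lambda(G_i^2)=-2x_i\lambda(G_i),\qquad \lambda(R_i)=-x_i\lambda(G_i).$$
The second then reads $\lambda(G_i')=\lambda(G_i)$. The third reads
$$-2\lambda(G)+\lambda(2\xi+3L-2e-2G)-2n\eta=-2\lambda\big(\xi-\tfrac12L+e\big),$$
that is, $\lambda(2\xi+L-2G)=n\eta$. So any $\gamma\in\Supp\eta$ satisfies
$$G\cdot\gamma=\tfrac12\Delta_2\cdot\beta,\qquad(2\xi+L-2G)\cdot\gamma=n .$$
It has degree zero on the divisors in $I$, by Proposition \ref{points}. Formula \eqref{c1} now gives
\[
n+1=c_1(X)\cdot\gamma=n-\big(K_B+\tfrac12\Delta_1+\tfrac12\Delta_2\big)\cdot\beta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{single}]
The surface $S$ is birational to the double cover of $B$ branched along $\Delta_1$. Since $p_g(S)>0$ and $p_g(B)=0$, the class $K_B+\frac12\Delta_1$ is effective. So Proposition \ref{degree} contradicts Proposition \ref{nef}.
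\end{proof}

\section{Comparison with cubics and Gushel--Mukai fourfolds}

We use a theorem of Morrison \cite{morrison}: if $Z$ is a smooth projective surface with $p_g(Z)=1$, then $T(Z)$ is Hodge isometric to the transcendental lattice of a projective K3 surface.

\begin{theorem}\label{lattice}
Let $Y$ be a smooth projective rationally connected fourfold with $h^{3,1}(Y)=1$ and without an associated K3 surface. Suppose that $Y$ is birational to a quadric surface bundle with discriminant double cover $S$. Then $p_g(S)=1$, and $T(Y)$ is Hodge isometric to a sublattice of index two in $T(S)(-1)$.
\end{theorem}

\begin{proof}
The base of the bundle is rationally connected, hence rational. Let $X$ be the model of Proposition \ref{toroidal}. By Corollary \ref{follow} and Morrison's theorem, $T(Y)$ is Hodge isometric to a block of $X$. By Theorem \ref{single}, this block is the whole of $T(X)$. So $p_g(S)=1$ and $T(Y)$ has index at most two in $T(S)(-1)$. Morrison's theorem excludes index one.
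\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $Y$ has an associated K3 surface, (2) holds with $\alpha=0$. Otherwise we apply Theorem \ref{lattice} and write $T(S)\simeq T(\Sigma)$. A sublattice of index two in $T(\Sigma)$ is the kernel of a Brauer class of order two, which proves (2). Assertion (1) follows, since $T(\Sigma)$ has rank at most $21$.

For (3), projection from a plane makes a cubic containing it birational to a quadric surface bundle. Conversely, suppose that $Y$ is birational to such a bundle. By Theorem \ref{lattice}, $p_g(S)=1$ and $T(S)$ has rank $21$. On the minimal model of $S$, Noether's formula gives $b_2=22-8h^{1,0}-K^2$. Hence $h^{1,0}=0$, $K^2=0$, and the Picard number is one. So this minimal model is a K3 surface. The involution $\iota$ acts by $+1$ on its Picard group and by $-1$ on its transcendental lattice. Their common discriminant group is therefore killed by $2$, and the K3 surface has degree two.

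It follows that $T(Y)$ has discriminant $8$. Since $H^4(Y,\ZZ)$ is unimodular, so does the lattice of integral Hodge classes on $Y$. A cubic with this property contains a plane \cite{voisin}, \cite[Section 4.1]{hassett}. No smooth Gushel--Mukai fourfold has it, because the period map avoids the divisor $\mathcal D_8$; see \cite[Theorem 1.3]{ogrady} and \cite[Section 4]{debarre}.
\end{proof}

For the fourfolds considered in \cite{bgmp}, the remaining divisor disappears as well. The isometry in the next statement is also a direct consequence of the results of \cite{jg2}.

\begin{coro}
Let $Y$ be a smooth cubic or Gushel--Mukai fourfold without an associated K3 surface. If $Y$ is birational to a smooth Verra fourfold $X$, then $T(Y)$ and $T(X)$ are Hodge isometric, and have rank at most $20$.
\end{coro}

\begin{proof}
Since $h^{3,1}(X)=1$, the isometry follows from Corollary \ref{follow} and Morrison's theorem. The rank is at most $21$ by Theorem \ref{main}. If it equals $21$, then $Y$ is a cubic whose lattice of Hodge classes has rank two and discriminant $8$. So the discriminant group of $T(Y)$ has order $8$ and is generated by two elements. On $X$, the classes from $\PP^2\times\PP^2$ span a lattice with discriminant group $(\ZZ/2)^3$. Comparing discriminants shows that it is the whole lattice of integral Hodge classes, a contradiction.
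\end{proof}

\begin{remark}
Quadrics cannot be replaced by arbitrary del Pezzo surfaces in Theorem \ref{main}. Take a line in a cubic fourfold and project from a general plane through it. The generic fibre is a smooth cubic surface containing the line, and contracting the line gives a quartic del Pezzo surface. We have not been able to treat fibrations in sextic del Pezzo surfaces, for which we lack an analogue of Proposition \ref{degree}. Nor does our method decide which fourfolds with an associated K3 surface are birational to quadric surface bundles; all the rational ones are.
\end{remark}

\end{document}
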